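\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eL}{\mathrm{L}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Np}{N^{1,p}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Poincar\'e inequalities and Cheeger's theorem\\ for nondoubling measures}
\author{Claude}
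\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
Let $X$ be a geometrically doubling metric space with a measure $\mu$ which
supports a $(p,p)$-Poincar\'e inequality. We show that Cheeger's
differentiation theorem holds on $X$ without any doubling or growth condition on
$\mu$: there are charts of bounded dimension in which every Lipschitz function
is differentiable after removing a set of arbitrarily small measure. An infinitely
iterated bow-tie shows that the removal is necessary. The charts push $\mu$ forward
to absolutely continuous measures. In particular, every such measure on
a Euclidean space is rectifiable.

The main tool is a Lipschitz truncation theorem for nondoubling measures, valid for
$p>1$. On complete spaces, it also identifies the minimal $p$-weak upper
gradient with the essential Lipschitz constant.}

\medskip
\noindent{\small \emph{Key words and phrases}:
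Bow-tie, differentiability, Lipschitz truncation, metric space,
nondoubling measure, Poincar\'e inequality, rectifiability, upper gradient.}

\medskip
\noindent{\small \emph{Mathematics Subject Classification} (2020):
Primary: 46E36; Secondary: 26D10, 28A75, 30L99, 49J52.}

\section{Introduction}

Let $w=1$ on $(-\infty,0]$ and $w(x)=x^{-1/2}$ on $(0,\infty)$. With the measure
$w\,dx$, the real line is a bow-tie in the sense of
Bj\"orn--Bj\"orn--Christensen~\cite{BBC}. Its two halves are out of balance at the
origin, so the measure is not doubling. Still, the $1$-Poincar\'e inequality holds on
every interval, because $w$ never decreases as one moves towards the origin.
Log-concave weights on $\R^n$ give many more examples of Poincar\'e
inequalities without doubling, see Ferone--Nitsch--Trombetti~\cite{FNT}.

In this paper $X=(X,d)$ is a \emph{geometrically doubling} metric space, i.e.\
every ball can be covered by a fixed number of balls of half the radius.
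Every subset of $\R^n$ qualifies, and completeness is not needed. The measure
$\mu$ is the completion of a Borel measure which is positive and finite on balls.
We consider the Poincar\'e inequality
\begin{equation} \label{eq-PI}
  \int_B |u-u_B|^p\,d\mu \le C_P\, r^p \int_{\la B} g^p\,d\mu,
\end{equation}
for all balls $B=B(x,r)$, all $u$ which are integrable on balls and all upper
gradients $g$ of $u$. Here $1\le p<\infty$, $\la\ge1$, $\la B=B(x,\la r)$ and $u_B$ is
the mean value of $u$ over $B$. By the \emph{data} we mean $p$, $\la$, $C_P$ and the
geometric doubling constant.

The usual $(p,p)$-Poincar\'e inequality, with mean values on both sides, implies
\eqref{eq-PI}. For doubling measures, \eqref{eq-PI} is equivalent to the usual
$p$-Poincar\'e inequality, see Haj\l asz--Koskela~\cite{HaKo}. On the other hand, a
$(q,p)$-Poincar\'e inequality with $q>p$ forces $\mu$ to be doubling, by
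Alvarado--Haj\l asz~\cite{AH}.

Cheeger~\cite{Ch} proved that a space with a doubling measure and a Poincar\'e
inequality is covered by finite-dimensional charts in which Lipschitz functions
are differentiable a.e. Our goal is to show that this differentiable structure does
not depend on the measure being doubling.

Let $A\subset X$ be bounded and measurable and let $\varphi:X\to\R^n$ be Lipschitz.
We call a measurable map $df:A\to\R^n$ a \emph{Lusin differential} of $f$ with
respect to $(A,\varphi)$ if for every $\eps>0$ there is a closed set $K\subset A$
such that $\mu(A\setminus K)<\eps$ and
\begin{equation} \label{eq-diff}
  \lim_{r\to0}\ \sup_{\substack{x,y\in K\\ 0<d(x,y)<r}}
  \frac{|f(y)-f(x)-df(x)\cdot(\varphi(y)-\varphi(x))|}{d(x,y)}=0.
\end{equation}

\begin{thm} \label{thm-main}
Assume that \eqref{eq-PI} holds for some $1\le p<\infty$. Then there are countably
many disjoint bounded measurable sets $A_i$, covering almost all of $X$, and
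Lipschitz maps $\varphi_i:X\to\R^{n_i}$, with $n_i\ge0$ bounded in terms of the data,
such that for each $i$\textup{:}
\begin{enumerate}
\item \label{m-a}
every Lipschitz function $f:X\to\R$ has an a.e.\ unique Lusin differential with
respect to $(A_i,\varphi_i)$\textup{;}
\item \label{m-b}
the image of $\mu|_{A_i}$ under $\varphi_i$ is absolutely continuous with respect to
the Lebesgue measure on $\R^{n_i}$.
\end{enumerate}
\end{thm}

If $\mu$ is doubling, then the restriction $y\in K$ can be dropped at density points
$x$ of $K$. Part~\ref{m-a} then becomes Cheeger's theorem, while \ref{m-b} is
Cheeger's conjecture, proved by De Philippis--Marchese--Rindler~\cite{DMR}.
In general the set $K$ is needed, see Example~\ref{ex-bowtie}, where
$\mu$ fails to be pointwise doubling at almost every point.
Example~\ref{ex-cube} shows that the assumption on the metric cannot be omitted.

In Euclidean spaces that assumption is automatic, and the Poincar\'e inequality alone
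implies rectifiability.

\begin{cor} \label{cor-rect}
Assume that \eqref{eq-PI} holds and that $X$ admits a bi-Lipschitz embedding into a
Euclidean space. Then almost all of $X$ is covered by countably many measurable sets
$G$, each of which is bi-Lipschitz equivalent to a subset of some $\R^n$ and
satisfies $\mu|_G\ll\mathcal H^n$, where $n$ may depend on $G$.
\end{cor}

Theorem~\ref{thm-main} rests on a local form of the following Lipschitz truncation
theorem.

\begin{thm} \label{thm-trunc}
Assume that \eqref{eq-PI} holds with $p>1$. Let $u$ be integrable on balls, with an
upper gradient $g\in L^p(X)$. Then for every $t>0$ there is a set $F$ such that
$u|_{X\setminus F}$ is $t$-Lipschitz and
\[
  \mu(F)\le \frac{C}{t^p}\int_X g^p\,d\mu,
\]
where $C$ depends only on the data.
\end{thm}

Cheeger also showed that the minimal $p$-weak upper gradient $g_u$ of a Lipschitz
function is its pointwise Lipschitz constant. This too has a nondoubling version.
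The \emph{essential Lipschitz constant} $\eL u$ is the a.e.\ largest measurable
function such that $\eL u\le t$ a.e.\ on every measurable set on which $u$ is
$t$-Lipschitz.

\begin{cor} \label{cor-Newt}
Assume that \eqref{eq-PI} holds with $p>1$ and let $u\in\Np(X)$. Then $u$ has a Lusin
differential with respect to each $(A_i,\varphi_i)$, and $g_u\le\eL u\le Cg_u$ a.e.
If $X$ is complete, then $g_u=\eL u$ a.e.
\end{cor}

Cheeger's theorem has been extended by Keith~\cite{Keith}, Bate~\cite{Bate} and
Bate--Li~\cite{BateLi}, among others. The measures in these results are pointwise
doubling a.e., and Bate--Speight~\cite{BS} showed that pointwise differentiability
forces this. They also constructed a nondoubling Laakso space on which Lipschitz
functions are approximately differentiable. For general measures,
Eriksson-Bique--Soultanis~\cite{EBS} obtained charts in which Newtonian functions
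are differentiable along almost every curve. That requires no Poincar\'e
inequality, but it does not compare values at points on different curves, as
\eqref{eq-diff} does, and it does not imply rectifiability.

For doubling measures, Theorem~\ref{thm-trunc} follows by telescoping over
concentric balls and using the maximal function, see Acerbi--Fusco~\cite{AF}
and~\cite{HaKo}. Ambrosio--Bru\`e--Trevisan~\cite{ABT} obtained Lipschitz truncation
in Gaussian and $\mathrm{RCD}(K,\infty)$ spaces from gradient bounds for the heat
semigroup. We have no such bounds, and each step of the telescoping argument loses
the uncontrolled ratio between the measures of two concentric balls.

Instead, we sum over all scales the measures of the sets where $u$ is far from its
median, and estimate this sum in two ways. A level set argument in the spirit of
De Giorgi gains a small factor but lowers the threshold for being far.
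A corona construction, in the sense of Carleson and David--Semmes~\cite{DS},
raises the threshold again at a fixed cost. It subtracts from $u$ logarithmic
averages of discrete convolutions, and is controlled by M.~Riesz's inequality for the
discrete Hilbert transform. Throughout, energies are compared with measures of
enlarged balls, an idea from nonhomogeneous harmonic analysis, see
Nazarov--Treil--Volberg~\cite{NTV}.

We do not know if Theorem~\ref{thm-trunc} holds for $p=1$, nor if a
$(1,p)$-Poincar\'e inequality with $p>1$ is enough in Theorem~\ref{thm-main}.

The paper is organized as follows. Section~\ref{sect-prel} contains the notation and
the discrete convolutions. The main estimate is proved in Section~\ref{sect-Carl}, and
Theorem~\ref{thm-trunc} is deduced from it in Section~\ref{sect-trunc}.
In Section~\ref{sect-charts} we prove Theorem~\ref{thm-main} and the two
corollaries. The examples are given in Section~\ref{sect-ex}.

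\section{Preliminaries} \label{sect-prel}

A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if
$|u(x)-u(y)|\le\int_\gamma g\,ds$ for every nonconstant rectifiable curve $\gamma$
with end points $x$ and $y$. The \emph{Newtonian space} $\Np(X)$ consists of the
$p$-integrable functions having a $p$-integrable upper gradient. We refer to
Bj\"orn--Bj\"orn~\cite{BB} for these notions and for the minimal $p$-weak upper
gradient $g_u$.

Balls are open and come with a centre $x_B$ and a radius $r_B$. The letter $C$, the
symbol $\lesssim$ and the words ``boundedly many'' refer to constants depending only
on the data. Further dependence is shown by subscripts. Suprema over empty sets
are $0$. Set
\[
  E(u,B)=r_B^{-p}\int_B|u-u_B|^p\,d\mu
  \quad\text{and}\quad
  \Lip u(x)=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d(x,y)}.
\]
For Lipschitz functions, $\Lip u$ is an upper gradient. Thus \eqref{eq-PI} and
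McShane's extension theorem give
\begin{equation} \label{eq-PI-Lip}
  E(u,B)\le C_P\int_{\la B}(\Lip u)^p\,d\mu
  \quad\text{if $u$ is Lipschitz on $\la B$.}
\end{equation}
This is the only form of the Poincar\'e inequality used for Theorem~\ref{thm-main}.

For an interval $I=[a,b]$ and $t>0$, let
\[
  s(u,B,I)=\min\{\mu(B\cap\{u\le a\}),\mu(B\cap\{u\ge b\})\},
  \qquad
  \delta_t(u,B)=\sup_{|I|=tr_B}s(u,B,I).
\]
Shrinking $I$ can only increase $s(u,B,I)$, so $\delta_t$ is nonincreasing in $t$.
Applying \eqref{eq-PI-Lip} to the truncation of $u$ at the end points of $I$ gives
\begin{equation} \label{eq-level}
  s(u,B,I)\lesssim\Bigl(\frac{r_B}{|I|}\Bigr)^p
     \int_{\la B\cap\{u\in I\}}(\Lip u)^p\,d\mu .
\end{equation}
By $m_B$ we denote a fixed median of $u$ on $B$, so that both $\{u\le m_B\}$ and
$\{u\ge m_B\}$ occupy at least half of the measure of $B$. Then
\begin{equation} \label{eq-median}
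  \mu(B\cap\{\pm(u-m_B)\ge tr_B\})\le\delta_t(u,B).
\end{equation}

The following lemma reduces Theorem~\ref{thm-main} to the case $p>1$. When $\la>1$
and $\mu$ is not doubling, it is not a direct consequence of H\"older's inequality.

\begin{lem} \label{lem-raise}
If \eqref{eq-PI-Lip} holds and $q>p$, then it also holds with $p$ and $\la$ replaced
by $q$ and $2\la$, with a constant depending only on $q$ and the data.
\end{lem}

\begin{proof}
Let $u$ be Lipschitz on $2\la B$, $g=\Lip u$ and $r=r_B$. Cover $\la B$ by $J\lesssim1$
balls $B'$ of radius $r/2$ centred in $\la B$. Split an interval $I$ of length $tr$
into $2J+1$ equal closed intervals, and let $I_0,\dots,I_J$ be every other one of
them. For each $j$, some $B'$ contains at least the fraction $1/J$ of the measure of
$G_j=\la B\cap\{u\in I_j\}$. Two indices share the same $B'$. For one of these,
$\mu(G_j)\le J\delta_{ct}(u,B')$, where $c=2/(2J+1)$. Now use \eqref{eq-level} for
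$I_j$ and the inequality $g^p\le(\gamma t)^p+(\gamma t)^{p-q}g^q$, where $\gamma>0$.
This gives
\[
  \delta_t(u,B)\le C\gamma^p\max_{B'}\delta_{ct}(u,B')
     +C\gamma^{p-q}t^{-q}\int_{\la B}g^q\,d\mu .
\]
Choose $\gamma$ so that $C\gamma^p\le c^q/2$ and iterate. Since $2\la B'\subset2\la B$,
all the balls stay in $2\la B$, which has finite measure. Hence
$\delta_t(u,B)\le C_qt^{-q}\int_{2\la B}g^q\,d\mu$.

We finish by Maz'ya's truncation argument. Let $v=\pm(u-m_B)$. The last estimate,
applied to truncations of $v$, shows that for all integers $k$,
\[
  2^{kq}\mu(B\cap\{v\ge2^{k+1}\})
  \le C_qr^q\int_{2\la B\cap\{2^k\le v\le2^{k+1}\}}g^q\,d\mu .
\]
Summing over $k$ and the two signs concludes the proof.
\end{proof}

From now on we assume that $p>1$, unless otherwise stated, and fix
\[
  \kappa=\frac1{100\la},\qquad \La_0=1000\la\qquad\text{and}\qquad\La=11\La_0 .
\]

\begin{deff}
A \emph{scale function} is a bounded $\kappa$-Lipschitz function
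$\rho:X\to[0,\infty)$. We let $U_\rho=\{\rho>0\}$, and denote by $\cF_\rho$ the space of
functions on $U_\rho$ which are Lipschitz on $B(x,25\la\rho(x))$ for every
$x\in U_\rho$.
\end{deff}

We will constantly use that
\begin{equation} \label{eq-slow}
  \tfrac34\rho(x)\le\rho\le\tfrac54\rho(x)\quad\text{on }B(x,25\la\rho(x)).
\end{equation}

For each dyadic number $r=2^k$, $k\in\mathbf Z$, fix a maximal $r/4$-separated subset
of $X$. The balls of radius $r$ centred in this set are called \emph{net balls}.
For scale functions $\beta$ and $\tau$, the \emph{band} $(\beta,\tau]$ is the
family of net balls $B$ with $\beta(x_B)<r_B\le\tau(x_B)$. The sum that we need to
estimate is
\[
  \Sigma_t(u;\beta,\tau)=\sum_{B\in(\beta,\tau]}\delta_t(u,B).
\]
Let $u\in\cF_\rho$ and $0<a\le\frac12$. By \eqref{eq-slow}, each point lies in $\la B$
for at most $C\log(1/a)$ balls $B\in(a\rho,\rho]$. Hence \eqref{eq-level} gives
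\begin{equation} \label{eq-layer}
  \Sigma_t(u;a\rho,\rho)\lesssim t^{-p}\log\frac1a\int_{U_\rho}(\Lip u)^p\,d\mu .
\end{equation}

Next we introduce discrete convolutions at a variable scale $\rho$. Choose a maximal
set of points $x_i\in U_\rho$ with $d(x_i,x_j)\ge\min\{r_i,r_j\}$ for $i\ne j$, where
$r_i=\rho(x_i)$. The balls $B_i=B(x_i,r_i)$ cover $U_\rho$. By \eqref{eq-slow} and
geometric doubling, each $25\la B_i$ meets boundedly many of the others. Let $\{\psi_i\}$
be a partition of unity on $U_\rho$ such that $\psi_i\ge0$ is $C/r_i$-Lipschitz and vanishes
outside $2B_i$. We call $W_i=5B_i$ the \emph{Whitney balls} of $\rho$, and set
\[
  S_\rho u=\sum_iu_{W_i}\psi_i
  \quad\text{and}\quad
  D_\rho u=\sum_i\frac{|u-u_{W_i}|}{r_i}\chi_{W_i}.
\]
The point of the next lemma is that it never compares the measures of two balls.

\begin{lem} \label{lem-conv}
Let $\rho$ and $\tau$ be scale functions with $a\tau\le\rho\le\tau$ for some $a>0$, and
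let $U=U_\tau$. If $u:U\to\R$ is integrable on each $W_i$, then $S_\rho u\in\cF_\tau$
and the following hold, with constants independent of $a$\textup{:}
\begin{enumerate}
\item \label{c-a}
$|u-S_\rho u|\lesssim\rho D_\rho u$ in $U$, and $S_\rho u$ is $CD_\rho u(x)$-Lipschitz
on $B(x,2\rho(x))$ for every $x\in U$. In particular, $\Lip S_\rho u\lesssim D_\rho u$.
\item \label{c-b}
$\int_G(D_\rho u)^p\,d\mu\lesssim\sum_{W_i\cap G\ne\varnothing}E(u,W_i)$ for measurable
$G\subset U$. If $u\in\cF_\tau$, then $\sum_iE(u,W_i)\lesssim\int_U(\Lip u)^p\,d\mu$.
\item \label{c-c}
If $r>\rho(x)$ and $W_i$ meets $B(x,r)$, then $5r_i\le10r$ and $x_i\in B(x,11r)$.
\item \label{c-d}
For every scale function $\tau'\le\tau$ and every $t>0$,
\[
 \Sigma_{t+2}(u;\rho,\tau')\le\Sigma_t(S_\rho u;\rho,\tau')+C\int_U(D_\rho u)^p\,d\mu .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $\rho\ge a\tau$, only finitely many $\psi_i$ are nonzero on $B(x,25\la\tau(x))$,
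and so $S_\rho u\in\cF_\tau$. If $2B_i$ meets $B(x,2\rho(x))$, then
$d(x,x_i)<4r_i+2\kappa d(x,x_i)$ and thus $x\in W_i$. Therefore
\begin{equation} \label{eq-local}
  S_\rho u-u(x)=\sum_{i:\,x\in W_i}(u_{W_i}-u(x))\psi_i\quad\text{on }B(x,2\rho(x)),
\end{equation}
which gives \ref{c-a}. Part~\ref{c-b} follows from \eqref{eq-PI-Lip} and the bounded
overlap of the balls $\la W_i\subset U$. In \ref{c-c}, we have
$r_i\le\frac43(1+\kappa)r\le2r$ by \eqref{eq-slow}. For \ref{c-d}, note that
\[
  \delta_{t+2}(u,B)\le\delta_t(S_\rho u,B)+\mu(B\cap\{|u-S_\rho u|>r_B\}).
\]
If $B\in(\rho,\tau']$, then $\rho<2r_B$ on $B$. Hence
$\sum_Br_B^{-p}\chi_B\lesssim\rho^{-p}$, and \ref{c-d} follows from \ref{c-a} and
Chebyshev's inequality.
\end{proof}

\section{A Carleson estimate} \label{sect-Carl}

In this section we remove the logarithm from \eqref{eq-layer} for bands in which the
energy is dominated by the measure. Fix $0<\eta\le\frac12$. Its only role is to make
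the sums finite, and no constant will depend on it.

\begin{deff} \label{def-conf}
A \emph{configuration} is a triple $(u,\beta,\tau)$, where $\beta$ and $\tau$ are scale
functions with $\beta\ge\eta\tau$, and $u\in\cF_\tau$ is such that the measure
$d\nu=(\Lip u)^p\,d\mu$ on $U=U_\tau$ is finite and satisfies
\begin{equation} \label{eq-Morrey}
  \nu(B(x,r))\le\mu(B(x,\La r))\quad\text{whenever }\beta(x)<r\le\tau(x).
\end{equation}
We let $\Phi(t)$ be the least constant such that
$\Sigma_t(u;\beta,\tau)\le\Phi(t)\nu(U)$ for all configurations.
\end{deff}

By \eqref{eq-layer}, we have the a priori bound
\begin{equation} \label{eq-apriori}
  \Phi(t)\lesssim t^{-p}\log\frac1\eta .
\end{equation}

\begin{prop} \label{prop-Carl}
There is $t_0$, depending only on the data, such that $\Phi(t_0)\le1$.
\end{prop}

This will follow from Lemmas~\ref{lem-DG} and~\ref{lem-corona}. The first of them gains
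the factor $t^{-p}$ at the price of a lower threshold.

\begin{lem} \label{lem-DG}
There is $0<c<1$, depending only on $\la$, such that
\[
  \Phi(t)\lesssim t^{-p}(1+\Phi(ct))\quad\text{for all }t>0.
\]
\end{lem}

\begin{proof}
Let $M\in[4\la,8\la)$ be dyadic, $\gamma=1/(24M)$ and $c=\gamma/4$. It suffices to show
that for every $b\ge1$,
\begin{equation} \label{eq-DG}
  \Phi(t)\le C\Phi(bt)+C_bt^{-p}(1+\Phi(ct)).
\end{equation}
Indeed, we can then fix $b$ with $Cb^{-p}\le\frac12$ and iterate \eqref{eq-DG}. Since
$\Phi$ is nonincreasing, and $C^j\Phi(b^jt)\to0$ by \eqref{eq-apriori}, this proves
the lemma.

Let $(u,\beta,\tau)$ be a configuration and $B=B(x,r)\in(\beta,\tau]$. By
\eqref{eq-layer}, the balls with $r>\tau(x)/(16M)$ contribute at most $Ct^{-p}\nu(U)$
to $\Sigma_t(u;\beta,\tau)$. For each remaining $B$, choose a net ball $B^*$ of radius
$Mr$ with centre within distance $Mr/4$ from $x$. Each $B^*$ is chosen for boundedly
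many $B$. Moreover, $\la B\subset\frac12B^*$ and
\begin{equation} \label{eq-range}
  \beta(y)<r_{B^*}\le\tfrac18\tau(y)\quad\text{for all }y\in\tfrac12B^*.
\end{equation}
In particular, $B^*\in(\beta,\tau]$. Take an interval $I$ of length $tr$ with
$\delta_t(u,B)\le2s(u,B,I)$.

\emph{Case}~1. $\dist(m_{B^*},I)\ge bMtr$.
Then $s(u,B,I)\le\delta_{bt}(u,B^*)$, by \eqref{eq-median}. These balls therefore
contribute at most $C\Phi(bt)\nu(U)$.

\emph{Case}~2. $\dist(m_{B^*},I)<bMtr$.
One of the two outer thirds of $I$ has distance at least $tr/6$ from $m_{B^*}$. Applying
\eqref{eq-level} to it gives $\delta_t(u,B)\lesssim t^{-p}\nu(F(B^*))$, where
\[
  F(P)=\{y\in\tfrac12P:4\gamma tr_P\le|u(y)-m_P|\le2btr_P\}.
\]
Let $n(y)$ be the number of dyadic radii $r\in(\beta(y),\frac18\tau(y)]$ such that
$y\in F(P)$ for some net ball $P$ of radius $r$. By \eqref{eq-range}, the balls in Case~2
contribute at most $Ct^{-p}\int_Un\,d\nu$. Thus \eqref{eq-DG} follows once we show that
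\begin{equation} \label{eq-n}
  \int_Un\,d\nu\le C_b\bigl(\nu(U)+\Sigma_{ct}(u;\beta,\tau)\bigr).
\end{equation}

For dyadic $r\in(\beta(y),\frac18\tau(y)]$, let $\mathcal M_r(y)$ be the set of medians
$m_P$ of the net balls $P$ with $y\in\frac12P$ and $r_P\in\{r,r/2\}$. Two consecutive such
sets always intersect. Call $r$ a \emph{jump} at $y$ if
$\diam\mathcal M_r(y)>\gamma tr$. Suppose that $r'\le r$ are both counted in $n(y)$,
with balls $P'$ and $P$, and that there is no jump in $[r',r]$. Then
$|m_P-m_{P'}|\le2\gamma tr$, and so
\[
  4\gamma tr\le|u(y)-m_P|\le2\gamma tr+2btr',
\]
i.e.\ $r\le br'/\gamma$. Hence each run of radii without jumps contributes at most $C_b$
to $n(y)$. Let $G_r$ be the set of $y\in U$ such that $r$ is a jump at $y$ and
$r>4\La\beta(y)$. Since there are boundedly many dyadic numbers in
$(\beta(y),4\La\beta(y)]$, we conclude that
\begin{equation} \label{eq-n-jump}
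  n\le C_b\Bigl(1+\sum_r\chi_{G_r}\Bigr).
\end{equation}

Let $\{y_i\}$ be a maximal $r/(4\La)$-separated subset of $G_r$. By \eqref{eq-Morrey},
\[
  \nu(G_r)\le\sum_i\mu(B(y_i,r/4)).
\]
For each $i$, the jump at $y_i$ provides net balls $P$ and $P'$ with
$|m_P-m_{P'}|>\gamma tr$, both containing $B(y_i,r/4)$. They are contained in a net ball
$P_i$ of radius $4r$ with centre in $B(y_i,r)$, and $P_i\in(\beta,\tau]$. By the
definition of medians,
\[
  \mu(B(y_i,r/4))\le\min\{\mu(P),\mu(P')\}\le2\delta_{ct}(u,P_i).
\]
Each net ball occurs as $P_i$ for boundedly many $i$. Thus
$\sum_r\nu(G_r)\lesssim\Sigma_{ct}(u;\beta,\tau)$, which together with
\eqref{eq-n-jump} proves \eqref{eq-n}.
\end{proof}

The next lemma allows us to start afresh on a set of small $\mu$-measure, even if that
set carries most of the energy.

\begin{lem} \label{lem-restart}
Let $(u,\beta,\tau)$ be a configuration, $\rho\le\tau$ be a scale function and $t\ge1$.
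Then
\[
  \Sigma_t(u;\beta,\rho)\lesssim\nu(U)+\Phi(t)\mu(U_\rho).
\]
\end{lem}

\begin{proof}
The function $\rho'=\frac12(\rho/\La-\beta)_+\le\tau$ is a scale function, and
$(u,\beta,\rho')$ is a configuration. If $B\in(\beta,\rho]$ and $r_B>\rho'(x_B)$, then
$\rho(x_B)<3\La r_B$. Hence, by \eqref{eq-layer},
\[
  \Sigma_t(u;\beta,\rho)\le C\nu(U)+\Phi(t)\nu(U_{\rho'}).
\]
Choose a maximal set of points $y_i\in U_{\rho'}$ with
$d(y_i,y_j)\ge\min\{s_i,s_j\}$ for $i\ne j$, where $s_i=\rho(y_i)/\La>\beta(y_i)$. The balls
$B(y_i,s_i)$ cover $U_{\rho'}$, while the balls $B(y_i,\La s_i)$ lie in $U_\rho$ and have
bounded overlap. So $\nu(U_{\rho'})\lesssim\mu(U_\rho)$, by \eqref{eq-Morrey}.
\end{proof}

We now come to the corona construction, which raises the threshold.

\begin{lem} \label{lem-corona}
For every $0<\theta<1$ there are $t_\theta$ and $C_\theta$ such that
\[
  \Phi(t)\le C_\theta(1+\Phi(t/\theta))\quad\text{for all }t\ge t_\theta.
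\]
\end{lem}

The packings in the proof are similar to those used by
Franchi--Haj\l asz--Koskela~\cite{FHK} for doubling measures.

\begin{proof}
Let $(u,\beta,\tau)$ be a configuration. The number $\eps>0$, the integer $J\ge4$ and the
number $T\ge1$ will be chosen at the end, in this order.

\emph{Step}~1. \emph{Stopping scales.}
We construct scale functions $\tau=\rho_1\ge\rho_2\ge\dots\ge\rho_{J+1}$. Assume that
$\rho_1,\dots,\rho_k$ have been chosen, where $k\le J$. Let
$\sigma_j=J^{-1}\max\{\rho_j,\eta\tau\}$ and
\[
  H_k=\sum_{j=1}^k\frac1{k-j+\frac12},\qquad
  v_k=\frac1{H_k}\sum_{j=1}^k\frac{S_{\sigma_j}u}{k-j+\frac12},\qquad
  w_k=u-v_k .
\]
Thus $w_k$ is a convex combination of the functions $e_j=u-S_{\sigma_j}u\in\cF_\tau$. By
Lemma~\ref{lem-conv},
\begin{equation} \label{eq-energy}
  \int_U\bigl((D_{\sigma_j}u)^p+(\Lip e_j)^p+(\Lip w_k)^p\bigr)\,d\mu\lesssim\nu(U).
\end{equation}

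Let $\rho\le\rho_k$ be a scale function. A \emph{$\rho$-packing} in a ball $B$ is a finite
family $\cQ$ of balls $Q$, not necessarily net balls, such that the balls $\la Q$ are
pairwise disjoint and
\[
  x_Q\in B,\qquad r_Q\le r_B,\qquad
  \max\{\rho(x_Q),\eta\tau(x_Q)\}<r_Q\le\rho_k(x_Q).
\]
We say that $\rho$ is \emph{admissible} if
\begin{equation} \label{eq-adm}
  \sum_{Q\in\cQ}E(w_k,Q)\le\eps^p\mu(\La_0B)
\end{equation}
for every ball $B$ with $r_B\le\sup\tau$ and every $\rho$-packing $\cQ$ in $B$.
Trivially, $\rho_k$ is admissible. The infimum of a totally ordered family of admissible
functions is admissible, because a packing for the infimum is a packing for some member
of the family. By Zorn's lemma there is a minimal admissible function, which we take as
$\rho_{k+1}$. Set $\beta_k=\max\{\rho_{k+1},\eta\tau\}$.

\emph{Step}~2. \emph{A consequence of minimality.}
We claim that there is a countable family $\cQ_k$ of balls $Q$, with pairwise disjoint
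$\la Q$, such that $\frac12\beta_k(x_Q)<r_Q\le\tau(x_Q)$ and
\begin{equation} \label{eq-cert}
  \eps^p\mu(U_{\rho_{k+1}})\le\sum_{Q\in\cQ_k}E(w_k,Q).
\end{equation}
Let $y\in U_{\rho_{k+1}}$ and consider the scale function
\[
  \rho=\min\{\rho_{k+1},\tfrac12\rho_{k+1}(y)+\kappa d(\,\cdot\,,y)\}.
\]
Then $\frac12\rho_{k+1}\le\rho\le\rho_{k+1}$ and $\rho(y)<\rho_{k+1}(y)$. By minimality,
\eqref{eq-adm} fails for some $\rho$-packing $\cQ^y$ in some ball $B^y$. Since this is not
a $\rho_{k+1}$-packing, it contains a ball $Q$ with $\rho(x_Q)<r_Q\le\rho_{k+1}(x_Q)$. The
definition of $\rho$ then shows that $\kappa d(x_Q,y)<r_Q$. Hence $200\la B^y$ contains
$y$. It also contains $\la Q$ for all $Q\in\cQ^y$.

By the $5$-covering lemma, we can select countably many $y$ so that the balls $200\la B^y$
are pairwise disjoint and the balls $\La_0B^y$ cover $U_{\rho_{k+1}}$. The union $\cQ_k$ of
the corresponding packings has the claimed properties.

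\emph{Step}~3. \emph{The last stopping set is small.}
We show that
\begin{equation} \label{eq-small}
  \mu(U_{\rho_{J+1}})\lesssim(\eps\log J)^{-p}\nu(U).
\end{equation}
For $w\in\cF_\tau$, consider the (possibly infinite) seminorms
\[
  \|w\|_k=\Bigl(\sum_{Q\in\cQ_k}E(w,Q)\Bigr)^{1/p}
  \quad\text{and}\quad
  \|w\|_*=\Bigl(\sum_iE(w,W_i)\Bigr)^{1/p},
\]
where $W_i$ are the Whitney balls of $\eta\tau$. On each $Q\in\cQ_k$ we have
$\eta\tau\le\beta_k\le3r_Q$. Applying \eqref{eq-PI-Lip} to $S_{\eta\tau}w$ and using
Lemma~\ref{lem-conv}\,\ref{c-a}, we get
\[
  E(w,Q)\lesssim E(S_{\eta\tau}w,Q)+r_Q^{-p}\int_Q|w-S_{\eta\tau}w|^p\,d\mu
  \lesssim\int_{\la Q}(D_{\eta\tau}w)^p\,d\mu .
\]
If $k<j\le J$, then $\sigma_j\le\beta_k/J\le3r_Q/J$ on $Q$, and thus
$E(e_j,Q)\lesssim J^{-p}\int_Q(D_{\sigma_j}u)^p\,d\mu$. Summing these estimates over $Q$ and
using Lemma~\ref{lem-conv}\,\ref{c-b} and \eqref{eq-energy}, we obtain
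\begin{equation} \label{eq-three}
  \|w\|_k\lesssim\|w\|_*,\qquad \|e_j\|_*^p\lesssim\nu(U),\qquad
  \|e_j\|_k\lesssim J^{-1}\nu(U)^{1/p}\quad\text{if }j>k.
\end{equation}

Since $p>1$, the inequality of M.~Riesz~\cite{Riesz} says that
\[
  \sum_{k=1}^J\biggl|\sum_{j=1}^J\frac{a_j}{k-j+\frac12}\biggr|^p
  \le C\sum_{j=1}^J|a_j|^p\quad\text{for all }a_1,\dots,a_J\in\R,
\]
with $C$ depending only on $p$. Apply it with $a_j=(e_j(x)-(e_j)_{W_i})/r_{W_i}$,
integrate over $x\in W_i$ and sum over $i$. This yields
\[
  \sum_{k=1}^J\|f_k\|_*^p\lesssim J\nu(U),
  \quad\text{where }f_k=\sum_{j=1}^J\frac{e_j}{k-j+\frac12}.
\]
So there is $k>J/2$ with $\|f_k\|_*^p\lesssim\nu(U)$. The terms of $f_k$ with $j\le k$ add up
to $H_kw_k$. Hence, by \eqref{eq-three},
\[
  H_k\|w_k\|_k\le\|f_k\|_k+2\sum_{j=k+1}^J\|e_j\|_k\lesssim\nu(U)^{1/p}.
\]
As $H_k\ge\log k\ge\frac12\log J$ and $\rho_{J+1}\le\rho_{k+1}$, the estimate
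\eqref{eq-small} now follows from \eqref{eq-cert}.

\emph{Step}~4. \emph{The set where $v_k$ is steep.}
For $1\le j\le J$, let $Z_j$ be the set of $x\in U$ such that $S_{\sigma_j}u$ is not
$T$-Lipschitz on $B(x,\sigma_j(x))$. Define
\[
  \zeta(y)=\kappa\max_{1\le j\le J}\ \sup_{x\in Z_j}
     \bigl(\tfrac12\sigma_j(x)-d(x,y)\bigr)_+ .
\]
This is a scale function and $\zeta\le\tau$. If $x\in Z_j$ and $d(x,y)<\frac12\sigma_j(x)$,
then $B(x,\sigma_j(x))\subset B(y,2\sigma_j(y))$, and so $T\lesssim D_{\sigma_j}u(y)$ by
Lemma~\ref{lem-conv}\,\ref{c-a}. Thus \eqref{eq-energy} gives
\begin{equation} \label{eq-zeta}
  \mu(U_\zeta)\lesssim JT^{-p}\nu(U).
\end{equation}
Let $\tau_k=\kappa\rho_k/(2J)$. For $j\le k$ we have $\tau_k\le\kappa\sigma_j/2$, and hence
$\zeta\ge\tau_k$ on $Z_j$. It follows that $v_k$ is $T$-Lipschitz on every
$B\in(\zeta,\tau_k]$. Consequently, for $t>2T$,
\begin{equation} \label{eq-subtract}
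  \delta_t(u,B)\le\delta_{t-2T}(w_k,B)\quad\text{if }B\in(\zeta,\tau_k].
\end{equation}

\emph{Step}~5. \emph{New configurations.}
Let $h_k=S_{\beta_k}w_k$, and let $B=B(x,r)$ with $\beta_k(x)<r\le\tau_k(x)$. Then
$\rho_k(x)\ge100r$. By Lemma~\ref{lem-conv}\,\ref{c-c}, the Whitney balls of $\beta_k$ which
meet $B$ have centres in $11B$ and radii at most $10r$. They can therefore be split into
boundedly many $\rho_{k+1}$-packings in $11B$. Since $\rho_{k+1}$ is admissible and
$\La=11\La_0$, Lemma~\ref{lem-conv} shows that
\[
  \int_B(\Lip h_k)^p\,d\mu\le(C_0\eps)^p\mu(\La B),
\]
where $C_0$ depends only on the data. Also, by Lemma~\ref{lem-conv} and \eqref{eq-energy},
\[
  \int_U(\Lip h_k)^p\,d\mu\lesssim\int_U(D_{\beta_k}w_k)^p\,d\mu\lesssim\nu(U).
\]
Hence $(h_k/(C_0\eps),\beta_k,\tau_k)$ is a configuration. For $t\ge4T+4$,
Lemma~\ref{lem-conv}\,\ref{c-d} now gives
\begin{equation} \label{eq-new}
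  \Sigma_{t-2T}(w_k;\beta_k,\tau_k)
  \lesssim\Bigl(1+\eps^{-p}\Phi\Bigl(\frac t{2C_0\eps}\Bigr)\Bigr)\nu(U).
\end{equation}

\emph{Step}~6. \emph{Conclusion.}
Let $t\ge4T+4$ and $\rho=\max\{\rho_{J+1},\zeta\}$. Every ball in $(\beta,\tau]$ belongs to
$(\beta,\rho]$, or to some $(\tau_k,\rho_k]$, or to some
$(\beta_k,\tau_k]\cap(\zeta,\tau_k]$. We estimate the first family by
Lemma~\ref{lem-restart}, \eqref{eq-small} and \eqref{eq-zeta}, the second by
\eqref{eq-layer}, and the third by \eqref{eq-subtract} and \eqref{eq-new}. As the
configuration was arbitrary, we get
\[
  \Phi(t)\le C\bigl((\eps\log J)^{-p}+JT^{-p}\bigr)\Phi(t)+CJ\log J
     +CJ\eps^{-p}\Phi\Bigl(\frac t{2C_0\eps}\Bigr).
\]
Let $\eps=\theta/(2C_0)$. Then choose $J$, and after that $T$, so large that the coefficient
of $\Phi(t)$ on the right-hand side is at most $\frac12$. Since $\Phi(t)<\infty$, this term
can be absorbed.
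\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-Carl}]
Let $c$ be as in Lemma~\ref{lem-DG} and use Lemma~\ref{lem-corona} with $\theta=c$. If
$ct\ge t_c$, then
\[
  \Phi(t)\lesssim t^{-p}(1+\Phi(ct))\lesssim t^{-p}(1+\Phi(t)).
\]
So $\Phi(t_0)\le\frac12(1+\Phi(t_0))$ for some $t_0$ depending only on the data. As
$\Phi(t_0)<\infty$, the claim follows.
\end{proof}

\section{Lipschitz truncation and Theorem~\ref{thm-trunc}} \label{sect-trunc}

We call $(u,g)$ a \emph{Poincar\'e pair} if $u:X\to\R$ and $g^p$ are integrable on balls,
$g\ge0$ and
\[
  E(u,B)\le\int_{\la B}g^p\,d\mu\quad\text{for all balls }B.
\]
Here $g$ need not be an upper gradient of $u$.

\begin{prop} \label{prop-local}
Let $(u,g)$ be a Poincar\'e pair. For every scale function $\tau$ there is a measurable set
$F_\tau\subset U_\tau$ such that $\mu(F_\tau)\lesssim\int_{U_\tau}g^p\,d\mu$ and
\[
  |u(x)-u(y)|\lesssim d(x,y)
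  \quad\text{if }x,y\in U_\tau\setminus F_\tau\text{ and }d(x,y)\le\tfrac18\tau(x).
\]
Moreover, $F_\tau\subset F_{\tau'}$ if $\tau\le\tau'$.
\end{prop}

\begin{proof}
Let $d\nu=g^p\,d\mu$ and $U=U_\tau$. Call a ball $B$ \emph{bad} if $r_B\le\tau(x_B)$ and
$\nu(25\la B)>\mu(\La B)$. Then
\[
  \beta=\sup_{B\text{ bad}}\bigl(r_B-\kappa d(\,\cdot\,,x_B)\bigr)_+
\]
is a scale function and $\beta\le\tau$. The set $U_\beta$ is the union of the balls
$100\la B$ with bad $B$. Since $25\la B\subset U$ for such $B$, the $5$-covering lemma shows
that $\mu(U_\beta)\le\nu(U)$.

Assume that $\nu(U)<\infty$. Let $0<\eta\le\frac12$, $\rho=\max\{\beta,\eta\tau\}$ and
$h=S_\rho u$. If $\rho(x)<r\le\tau(x)$, then $B=B(x,r)$ is not bad. By
Lemma~\ref{lem-conv}\,\ref{c-c}, $\la W_i\subset25\la B$ for all Whitney balls $W_i$ of $\rho$
which meet $B$. Hence, by Lemma~\ref{lem-conv}\,\ref{c-a} and~\ref{c-b},
\[
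  \int_B(\Lip h)^p\,d\mu\lesssim\nu(25\la B)\le\mu(\La B),
  \qquad
  \int_U(\Lip h)^p\,d\mu\lesssim\int_U(D_\rho u)^p\,d\mu\lesssim\nu(U).
\]
So $(h/C,\rho,\tau)$ is a configuration. With $t_1=Ct_0+2$, Proposition~\ref{prop-Carl} and
Lemma~\ref{lem-conv}\,\ref{c-d} give $\Sigma_{t_1}(u;\rho,\tau)\lesssim\nu(U)$. Letting
$\eta\to0$, we obtain
\[
  \Sigma_{t_1}(u;\beta,\tau)\lesssim\nu(U),
\]
which is of course true also if $\nu(U)=\infty$. By \eqref{eq-median}, the set
\[
  F_\tau=U_\beta\cup\bigcup_{B\in(\beta,\tau]}\{y\in B:|u(y)-m_B|\ge t_1r_B\}
\]
therefore satisfies $\mu(F_\tau)\lesssim\nu(U)$.

Let $x,y\in U\setminus F_\tau$ with $0<d(x,y)\le\frac18\tau(x)$. Choose a dyadic $r$ with
$2d(x,y)\le r<4d(x,y)$, and a net ball $B$ of radius $r$ with $d(x,x_B)<r/4$. Then
$x,y\in B$. Since $\beta(x)=0$ and $\tau(x)\ge2r$, we have $B\in(\beta,\tau]$. Thus
$|u(x)-u(y)|\le2t_1r\le8t_1d(x,y)$.

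Finally, if $\tau\le\tau'$, then $\beta\le\beta'$ for the corresponding function $\beta'$.
Each ball in $(\beta,\tau]$ either belongs to $(\beta',\tau']$ or is contained in
$U_{\beta'}$. Hence $F_\tau\subset F_{\tau'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-trunc}]
After changing $u$ on the null set where it is infinite, $(u,C_P^{1/p}g)$ is a Poincar\'e
pair. Apply Proposition~\ref{prop-local} with $\tau\equiv j$, $j=1,2,\dots$, and let $F$ be
the union of that null set and the increasing sets $F_j$. Then
$\mu(F)\lesssim\int_Xg^p\,d\mu$ and $u$ is $C$-Lipschitz on $X\setminus F$. Replacing $u$ and
$g$ by $Cu/t$ and $Cg/t$ completes the proof.
\end{proof}

\section{Charts and Theorem~\ref{thm-main}} \label{sect-charts}

The function $\eL u$ is the essential infimum of all functions which equal $t$ on a
measurable set where $u$ is $t$-Lipschitz, and $\infty$ elsewhere. Since $\mu$ is
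$\sigma$-finite, countably many of these suffice. Therefore
\begin{equation} \label{eq-pieces}
\begin{gathered}
  \text{almost all of $\{\eL u<t\}$ is covered by countably many}\\
  \text{measurable sets on which $u$ is $t$-Lipschitz.}
\end{gathered}
\end{equation}
It follows that $\eL(u+v)\le\eL u+\eL v$ and $\eL(au)=|a|\eL u$ a.e., and that
$\eL u=\eL v$ a.e.\ on $\{u=v\}$. As $X$ is separable, $\eL u\le t$ a.e.\ on every measurable
set on which $u$ is locally $t$-Lipschitz, and $\eL u\le\Lip u$ a.e.\ for Lipschitz $u$.

The next lemma is what we need from Section~\ref{sect-trunc}. Note that its proof does not
use the Lebesgue differentiation theorem.

\begin{lem} \label{lem-lsc}
If $(u,g)$ is a Poincar\'e pair, then $\eL u\lesssim g$ a.e. If $u_j$ are uniformly
Lipschitz and $u_j\to u$ uniformly, then for all bounded measurable $A$,
\begin{equation} \label{eq-lsc}
  \int_A(\eL u)^p\,d\mu\lesssim\liminf_{j\to\infty}\int_A(\Lip u_j)^p\,d\mu .
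\end{equation}
\end{lem}

\begin{proof}
Let $A$ be bounded and open, and $\tau=\min\{1,\kappa\dist(\,\cdot\,,X\setminus A)\}$.
Proposition~\ref{prop-local}, applied to multiples of $(u,g)$, shows that
\[
  t^p\mu(A\cap\{\eL u>t\})\le C\int_Ag^p\,d\mu\quad\text{for all }t>0.
\]
By outer regularity, this holds for all bounded measurable $A$. Hence the set
$\{(\eL u)^p>t^p>Cg^p\}$ is null for every rational $t>0$, which proves the first claim.

For the second one, pass to a subsequence along which the lower limit is attained and
$(\Lip u_j)^p$ converges weakly$^*$ in $L^\infty(X)$ to some $g^p$. Taking limits in
\eqref{eq-PI-Lip} shows that $(u,C_P^{1/p}g)$ is a Poincar\'e pair, and \eqref{eq-lsc}
follows from the first claim.
\end{proof}

Let $\varphi:X\to\R^n$ be $\ell$-Lipschitz, where $\ell\ge1$. Setting
$|\xi|_x=\eL(\xi\cdot\varphi)(x)$ for $\xi\in\Q^n$ and extending by continuity, we obtain
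for a.e.\ $x$ a seminorm on $\R^n$ with $|\xi|_x\le\ell|\xi|$. For each $\xi\in\R^n$, it
satisfies $|\xi|_x=\eL(\xi\cdot\varphi)(x)$ a.e. We say that $\varphi$ is
\emph{independent} on a bounded measurable set $A$ if $\mu(A)>0$ and $|\cdot|_x$ is a norm
for a.e.\ $x\in A$. As in Cheeger~\cite{Ch}, the charts will be independent maps of maximal
dimension.

\begin{lem} \label{lem-crit}
Let $f$ be measurable and finite a.e. A measurable map $\xi:A\to\R^n$ is a Lusin
differential of $f$ with respect to $(A,\varphi)$ if and only if
\begin{equation} \label{eq-crit}
  \eL(f-q\cdot\varphi)(x)=|\xi(x)-q|_x
  \quad\text{for all $q\in\Q^n$ and a.e.\ }x\in A.
\end{equation}
\end{lem}

\begin{proof}
Assume that $\xi$ is a Lusin differential, and let $K$ be as in \eqref{eq-diff}. If
$q'\in\Q^n$ and $\delta>0$, then $f-q'\cdot\varphi$ is locally $2\ell\delta$-Lipschitz on
$K\cap\{|\xi-q'|<\delta\}$. By subadditivity, the two sides of \eqref{eq-crit} differ by at
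most $3\ell\delta$ a.e.\ on this set. Varying $q'$, $\delta$ and $K$ gives \eqref{eq-crit}.

Conversely, assume \eqref{eq-crit} and let $j\ge1$. By \eqref{eq-pieces}, almost all of $A$
is a countable disjoint union of measurable pieces such that on each of them,
$|\xi-q|<1/j$ and $f-q\cdot\varphi$ is $\ell/j$-Lipschitz for some $q\in\Q^n$. For $x$ and
$y$ in the same piece, the quotient in \eqref{eq-diff}, with $df=\xi$, is at most $2\ell/j$.
By inner regularity, finitely many of the pieces have closed subsets, at positive distance
from each other, whose union $K_j$ satisfies $\mu(A\setminus K_j)<2^{-j}\eps$. Then
\eqref{eq-diff} holds with $K=\bigcap_jK_j$.
\end{proof}

The dimension is bounded by means of a trace computation, familiar from the theory of
$2$-summing operators.

\begin{lem} \label{lem-dim}
If $\varphi:X\to\R^n$ is independent on some set $A$, then $n\lesssim1$.
\end{lem}

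\begin{proof}
The space of norms on $\R^n$ is separable. So there are a norm $\|\cdot\|$ and a set
$K\subset A$ of positive measure such that $\|\xi\|\le|\xi|_x<2\|\xi\|$ for all $x\in K$ and
$\xi\ne0$. By \eqref{eq-pieces}, we can shrink $K$ so that $\xi\cdot\varphi$ is
$2$-Lipschitz on $K$ for all $\xi$ in a finite $\frac12$-net of the unit sphere of
$\|\cdot\|$. Then $\xi\cdot\varphi$ is $4\|\xi\|$-Lipschitz on $K$ for every $\xi\in\R^n$.

Let $W_i$ and $\psi_i$ correspond to the constant scale function $r>0$. Choose
$z_i\in W_i$, with $z_i\in K$ whenever $W_i$ meets $K$. The maps
$\varphi_r=\sum_i\varphi(z_i)\psi_i$ are uniformly Lipschitz and tend uniformly to
$\varphi$ as $r\to0$. For $x\in K$, let
\[
  a_i(x)=\frac{\varphi(z_i)-\varphi(x)}{r}\chi_{W_i}(x).
\]
Boundedly many of these vectors are nonzero, and $|\xi\cdot a_i(x)|\le40\|\xi\|$. As in
\eqref{eq-local},
\[
  \Lip(\xi\cdot\varphi_r)\lesssim\sum_i|\xi\cdot a_i|\lesssim\|\xi\|\quad\text{on }K.
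\]
Choose a sequence $r\to0$ along which the quadratic forms
\[
  \Gamma_r(\xi)=\frac1{\mu(K)}\int_K\sum_i(\xi\cdot a_i)^2\,d\mu
\]
converge to a form $\Gamma$. By \eqref{eq-lsc} and the Cauchy--Schwarz inequality,
$\|\xi\|^p\lesssim\|\xi\|^{p-1}\Gamma(\xi)^{1/2}$, i.e.\ $\|\xi\|^2\lesssim\Gamma(\xi)$. Let
$\xi_1,\dots,\xi_n$ be an orthonormal basis for $\Gamma$. Then
\[
  \sum_{k=1}^n(\xi_k\cdot a_i(x))^2=\sup_{\Gamma(\xi)=1}(\xi\cdot a_i(x))^2\lesssim1,
\]
and hence $n=\lim_{r}\sum_k\Gamma_r(\xi_k)\lesssim1$. None of the constants depends on $n$.
\end{proof}

For part~\ref{m-b} we use the following result from
Alberti--Bate--Marchese~\cite[Corollary~1.5\,(ii)]{ABM}. It builds on
Alberti--Marchese~\cite{AM} and De Philippis--Rindler~\cite{DR}.

\begin{thm} \label{thm-ABM}
Let $\sigma$ be a Radon measure on $\R^n$ which is not absolutely continuous. Then the
gradient is not closable from the Lipschitz functions to $L^p(\sigma)$. That is, there are
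uniformly Lipschitz $h_j\in C^1_c(\R^n)$ such that $h_j\to0$ uniformly and
$\nabla h_j\to w\ne0$ in $L^p(\sigma;\R^n)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Lemma~\ref{lem-raise}, we may assume that \eqref{eq-PI-Lip} holds with $p>1$. Given a set
of positive measure, consider the largest $n\ge0$ for which some $\varphi:X\to\R^n$ is
independent on some subset $A$ of it. By Lemma~\ref{lem-dim}, it exists and $n\lesssim1$.
A maximal disjoint family of sets $A$ obtained in this way is countable and covers almost
all of $X$. Fix one such pair $(A,\varphi)$.

\ref{m-a} Let $f$ be Lipschitz. Since $(\varphi,f)$ is not independent on any subset of $A$,
its seminorm on $\R^{n+1}$ has a nontrivial kernel for a.e.\ $x\in A$. As this seminorm is a
norm on $\R^n\times\{0\}$, the kernel is spanned by a unique vector of the form
$(-\xi(x),1)$. This gives \eqref{eq-crit}. Enumerate $\Q^n$, and let $q_j(x)$ be the first
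$q$ with $\eL(f-q\cdot\varphi)(x)<1/j$. Then $q_j\to\xi$ a.e., and so $\xi$ is measurable. By
Lemma~\ref{lem-crit}, it is a Lusin differential. It is a.e.\ unique, because
\eqref{eq-crit} determines $\xi(x)$ when $|\cdot|_x$ is a norm.

\ref{m-b} Let $n\ge1$ and suppose that the image $\sigma$ of $\mu|_A$ under $\varphi$ is not
absolutely continuous. Take $h_j$ and $w$ from Theorem~\ref{thm-ABM}, and let
$u_j=h_j\circ\varphi$. Clearly, $\nabla h_j\circ\varphi$ is a Lusin differential of $u_j$, so
$\eL u_j(x)=|\nabla h_j(\varphi(x))|_x$ a.e.\ in $A$ by Lemma~\ref{lem-crit}. Moreover,
\[
  \Lip(u_j-u_k)\le\ell\,|\nabla h_j-\nabla h_k|\circ\varphi,
\]
and $u_j-u_k\to u_j$ uniformly as $k\to\infty$. Hence \eqref{eq-lsc} gives
\[
  \int_A|\nabla h_j(\varphi(x))|_x^p\,d\mu(x)
  \lesssim\ell^p\int_{\R^n}|\nabla h_j-w|^p\,d\sigma .
\]
Letting $j\to\infty$ shows that $|w(\varphi(x))|_x=0$ for a.e.\ $x\in A$. Thus $w=0$
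$\sigma$-a.e., which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rect}]
Let $f=(f_1,\dots,f_k)$ be the embedding and $(A,\varphi)$ be one of the charts, of
dimension $n$. Almost all of $A$ is covered by countably many sets $K$ on which all $df_j$
are bounded and \eqref{eq-diff} holds for all $f_j$. For $x,y\in K$, we then have
\[
  d(x,y)\le C_f|f(x)-f(y)|\le C_{f,K}|\varphi(x)-\varphi(y)|+o(d(x,y)),
\]
uniformly as $d(x,y)\to0$. So $\varphi$ is bi-Lipschitz on all subsets $G\subset K$ of
sufficiently small diameter. If $Z\subset G$ and $\mathcal H^n(Z)=0$, then $\varphi(Z)$ is a
Lebesgue null set, and $\mu(Z)=0$ by Theorem~\ref{thm-main}\,\ref{m-b}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-Newt}]
By Theorem~\ref{thm-trunc} and McShane's theorem, almost all of $X$ is covered by countably
many sets on each of which $u$ agrees with a Lipschitz function on $X$. Since $\eL$ is local,
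Theorem~\ref{thm-main} and Lemma~\ref{lem-crit} provide the Lusin differentials.

If $u$ agrees with a $t$-Lipschitz function $v$ on a measurable set, then $g_u=g_v\le t$
a.e.\ there, by \cite[Corollary~2.21]{BB}. So $g_u\le\eL u$. As $g_u$ is an $L^p$-limit of
upper gradients, $(u,C_P^{1/p}g_u)$ is a Poincar\'e pair, and $\eL u\lesssim g_u$ by
Lemma~\ref{lem-lsc}.

Now let $X$ be complete. By Ambrosio--Gigli--Savar\'e~\cite{AGS} and
Eriksson-Bique~\cite{EB}, there are Lipschitz functions $u_j$ and functions
$g_j\ge\Lip u_j$ such that $u_j\to u$ and $g_j\to g_u$ in $L^p(X)$. Since $X$ is complete
and geometrically doubling, $\Np(X)$ is reflexive, by
Ambrosio--Colombo--Di~Marino~\cite{ACM} (see also~\cite{EBS}). Passing to convex
combinations by Mazur's lemma, we may thus assume that $u_j\to u$ in $\Np(X)$. Then
\[
  \eL u\le\eL u_j+\eL(u-u_j)\le g_j+Cg_{u-u_j}\to g_u\quad\text{in }L^p(X).\qedhere
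\]
\end{proof}

\section{An iterated bow-tie and the Hilbert cube} \label{sect-ex}

We first show that Lusin differentials cannot be replaced by pointwise differentials in
Theorem~\ref{thm-main}. The example is a Laakso space~\cite{Laakso} in which intervals of
very different weights are glued together at points, at all scales and locations. It is a
geometrically doubling variant of the example in Bate--Speight~\cite{BS}.

\begin{example} \label{ex-bowtie}
Equip $\Omega=\{0,1\}^{\mathbf N}$ with the product measure for which $\omega_k=1$ has
probability $1/(k+1)$, $k=1,2,\dots$\,. Let $T_k$ be the set of odd multiples of $2^{-k}$ in
$[0,1]$. Define the distance between $(t,\omega)$ and $(t',\omega')$ as the infimum of the
lengths of the paths in $[0,1]$ from $t$ to $t'$ which visit $T_k$ for every $k$ with
$\omega_k\ne\omega'_k$. Identifying points at distance zero in $[0,1]\times\Omega$ gives a
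compact metric space $X$. Let $\mu$ be the image of the product measure.

For $x=(t,\omega)$ and $r>0$, let $I=(t-r,t+r)\cap[0,1]$,
$S=\{k:T_k\cap I\ne\varnothing\}$ and
\[
  V(x,r)=I\times\{\omega':\omega'_k=\omega_k\text{ for all }k\notin S\}.
\]
Then $B(x,r)\subset V(x,r)\subset B(x,5r)$. The set $S$ contains all $k$ with $2^{-k}<r$, and
at most one $k$ with $2^{-k}\ge2r$. With the uniform measure on $\Omega$, the space would
therefore be Ahlfors $2$-regular. In particular, $X$ is geometrically doubling.

Next, we verify \eqref{eq-PI} for every $p\ge1$, with $\la=5$. Let $g$ be an upper gradient
of $u$, let $V=V(x,r)$ and let $E_k$ denote averaging over the $k$th digit. If $k\in S$, then
each $s\in I$ is within distance $\ell_k=\min\{2r,2^{1-k}\}$ from some $s'\in T_k\cap I$,
where the $k$th digit can be switched. Hence
\[
  |u-E_ku|(s,\omega')\le\biggl|\int_s^{s'}(g+E_kg)(z,\omega')\,dz\biggr|,
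\]
and so $\|u-E_ku\|_{L^p(V)}\le4\ell_k\|g\|_{L^p(V)}$. The $E_k$, $k\in S$, are commuting
contractions on $L^p(V)$, whose product is the averaging $E_S$ over all digits in $S$. Since
$\sum_{k\in S}\ell_k\le10r$, we get $\|u-E_Su\|_{L^p(V)}\le40r\|g\|_{L^p(V)}$. On $V$, the
function $E_Su$ depends only on $s\in I$ and has $E_Sg$ as an upper gradient. The Poincar\'e
inequality on $I$ now gives \eqref{eq-PI}.

Finally, consider the event that $\omega_k=1$ and $\dist(t,2^{-k}\mathbf Z)\ge2^{-k-2}$. It
has probability $1/(2k+2)$, and these events are independent for even $k$. By the
Borel--Cantelli lemma, a.e.\ $x=(t,\omega)$ lies in infinitely many of them. For such $k$ and
$r=2^{-k-2}$, the first $k$ digits are fixed in $V(x,r)$, while all digits from the $k$th
onwards are free in $V(x,8r)$. Hence
\[
  \mu(B(x,40r))\ge\mu(V(x,8r))\ge(k+1)\mu(B(x,r)).
\]
Thus $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))=\infty$ for a.e.\ $x$. By
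\cite[Corollary~2.6]{BS}, this upper limit is finite a.e.\ in every space which is covered by
countably many charts where Lipschitz functions are pointwise differentiable a.e. So $X$ has
no such covering.
\end{example}

Our last example shows that a Poincar\'e inequality alone does not give finite-dimensional
charts, even on a compact space.

\begin{example} \label{ex-cube}
Let $X=\prod_{j=1}^\infty[0,1/j]$, with the supremum metric and the product of the normalized
Lebesgue measures. This space is not geometrically doubling. Its balls of radius $r$ are
products of intervals of length at most $2r$, and $\sum_j|\partial_ju|\le g$ a.e.\ for square
integrable upper gradients $g$ of $u$. By the tensorization of variances, \eqref{eq-PI} holds
with $p=2$ and $\la=1$. Fubini's theorem and the Lebesgue density theorem in $\R^m$ show that
\[
  \eL\Bigl(\sum_{j=1}^m\xi_jx_j\Bigr)=\sum_{j=1}^m|\xi_j|
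  \quad\text{a.e., for all }m\text{ and }\xi\in\R^m.
\]
Lemma~\ref{lem-crit} only uses the separability of $X$. By that lemma, Lusin differentials of
the coordinate functions with respect to a common pair $(A,\varphi)$ would be linearly
independent a.e.\ in $A$. This is impossible if $\mu(A)>0$, since there are infinitely many
coordinates.
\end{example}

\end{document}
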